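\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\ind}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Markov solutions are extremal]{Markov solutions of non-degenerate martingale problems are extremal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the martingale problem for a uniformly elliptic operator on $\bR^d$ with bounded measurable coefficients. When $d\ge3$ it may have many solutions with the same starting point. We show that every solution with the Markov property is an extreme point of the set of solutions. Equivalently, it has the martingale representation property.

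The result allows time-dependent coefficients, bounds that hold only locally, and an arbitrary jump kernel. It also holds for strong Markov solutions of stable-like problems with measurable kernels. This answers positively, for these non-degenerate operators, a question raised by Jacod and Yor in 1977 and by Stroock and Yor in 1980. Without non-degeneracy the answer is known to be negative.

The proof compares Doob $h$-transforms by orthogonal martingales with hitting estimates that such transforms leave intact. Examples show that local uniform ellipticity cannot be replaced by positive definiteness at every point.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

A continuous martingale can be conditioned to stay above a level by using the martingale itself as a density. Let $N$ be a bounded continuous martingale with $N_0=0$, let $\kappa>0$, and let $\sigma$ be the hitting time of $-\kappa$. Under the Doob $h$-transform
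\begin{equation}\label{e:tilt}
d\bP'=\Bigl(1+\frac{N_\sigma}{\kappa}\Bigr)\,d\bP
\end{equation}
the process $N$ never reaches $-\kappa$. If $X$ is a semimartingale with $[X,N]=0$, then by Girsanov's theorem the drift, the diffusion matrix and the jump kernel of $X$ are the same under $\bP'$ as under $\bP$. The following example shows that these two facts conflict when $N$ can be read off from the current position of $X$.

\begin{example}\label{ex:BM}
Let $X$ be a Brownian motion in some filtration. Suppose that $N_t=u(t,X_t)$ is a martingale with $N_0=0$ and $[X,N]=0$, where $u$ is bounded and continuous. Under $\bP'$ the process $X$ is still a Brownian motion, so $(t,X_t)$ enters each nonempty open set with positive probability. But it never enters $\{u<-\kappa\}$, so this set is empty. The same applies to $-u$ and to every $\kappa>0$. Thus $N=0$.

Something like the relation $N_t=u(t,X_t)$ is needed. If $B$ and $W$ are independent Brownian motions and $X=\int(2+\tanh B)\,dW$, then $B$ can be recovered from the quadratic variation of $X$. It is therefore a martingale in the filtration of $X$ that is orthogonal to $X$. This process $X$ is not Markov.
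\end{example}

We will show that the Markov property rules out such orthogonal martingales for all sufficiently non-degenerate semimartingales. Consider an operator
\[
\begin{split}
L_tf(x)={}&\tfrac12\tr\bigl(a(t,x)\nabla^2f(x)\bigr)+b(t,x)\cdot\nabla f(x)\\
&+\int\bigl(f(x+y)-f(x)-y\cdot\nabla f(x)\ind\{|y|\le1\}\bigr)\,F(t,x,dy)
\end{split}
\]
with Borel coefficients. A law on the space of c\`adl\`ag paths in $\bR^d$ \emph{solves the martingale problem for $L$} if the coordinate process $X$ is a semimartingale with differential characteristics $(b,a,F)(t,X_t)$. This amounts to $f(X_t)-\int_0^tL_sf(X_s)\,ds$ being a local martingale for bounded $f\in C^2$ \cite[II.2.42]{JS}. The solutions with a given initial law form a convex set. By the theorem of Jacod and Yor \cite{JY}, its extreme points are the solutions under which every local martingale is a function of $X_0$ plus stochastic integrals against the continuous martingale part and the compensated jump measure of $X$.

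In particular, uniqueness implies martingale representation. However, Nadirashvili \cite{Nad} showed that uniqueness can fail when $d\ge3$, even if $b=0$, $F=0$ and $a$ is bounded and uniformly elliptic; see also \cite{Saf}. Krylov's selection procedure (\cite{Kr73}, \cite[Chapter 12]{SV}) then produces some strong Markov solutions, and these are extremal by construction. It says nothing about other Markov solutions, such as those obtained as limits when the coefficients are smoothed.

Jacod and Yor \cite[Proposition 4.4]{JY} proved that all strong Markov solutions of a particular one-dimensional problem are extremal. They asked \cite[p.~123]{JY} whether this remains true for more general problems, including multidimensional ones with jumps. Stroock and Yor \cite{SY} took up the question for diffusions. Criens and Urusov \cite{CU} recently treated regular one-dimensional diffusions that are semimartingales. They showed that martingale representation holds exactly when the scale function is absolutely continuous, and in this way they found a strong Markov solution that is not extremal. So some condition on the coefficients is necessary. As far as we know, the question has remained open for uniformly elliptic diffusions in dimensions $d\ge3$.

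Our conditions involve no continuity of the coefficients. Let $D\subseteq\bR^d$ be open and connected. Let $X$ be a semimartingale, in a filtration $(\cF_t)$ satisfying the usual conditions, such that $X$ and its left limits take values in $D$. Suppose that its characteristics, for the truncation $y\ind\{|y|\le1\}$, are $b_t\,dt$, $a_t\,dt$ and $\nu(dt,dy)=F_t(dy)\,dt$. Write $X^c$ for the continuous martingale part of $X$ and $\mu$ for its jump measure, and put
\[
b_t^r:=b_t-\int_{r<|y|\le1}y\,F_t(dy),\qquad 0<r\le1.
\]

\begin{definition}\label{d:nondeg}
The process $X$ is \emph{non-degenerate of order} $\alpha\in(0,2]$ if for each compact $K\subset D$ and each $T<\infty$ there is a constant $\Lambda\ge1$ such that the following bounds hold $dt\otimes\bP$-a.e.\ on $\{t\le T,\ X_t\in K\}$.
\begin{itemize}
\item If $\alpha=2$,
\begin{equation}\label{e:order2}
a_t\ge\Lambda^{-1}I,\qquad |b_t|+|a_t|+\int(1\wedge|y|^2)\,F_t(dy)\le\Lambda.
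\end{equation}
\item If $\alpha<2$, then $a_t=0$, $F_t(dy)\ge\Lambda^{-1}|y|^{-d-\alpha}\ind\{|y|\le\Lambda^{-1}\}\,dy$, and
\[
r^{\alpha-1}|b_t^r|+r^\alpha\int(1\wedge|y/r|^2)\,F_t(dy)\le\Lambda,\qquad 0<r\le1.
\]
\end{itemize}
\end{definition}

The second case includes $F_t(dy)=k(t,X_t,y)|y|^{-d-\alpha}\,dy$ with $k$ Borel and bounded between positive constants, provided that $\alpha>1$ and $b$ is bounded, or that $k$ is even in $y$ and $b=0$.

We call $X$ \emph{Markov} if $\bE[f(X_T)\mid X_s,\,s\le t]=\bE[f(X_T)\mid X_t]$ for all $t<T$ and bounded Borel $f$. We call it \emph{strong Markov} if for each such $T$ and $f$ there is a Borel function $v$ with $\bE[f(X_T)\mid\cF_\tau]=v(\tau,X_\tau)$ on $\{\tau<T\}$ for every stopping time $\tau$. Both notions concern a single law. No family of solutions indexed by the starting point is required.

\begin{theorem}\label{t:main}
Let $\bP$ solve the martingale problem for $L$, and let $(\cF_t)$ be the usual augmentation of the filtration of $X$. Suppose that
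\begin{itemize}
\item $X$ is non-degenerate of order $2$ and Markov, or
\item $X$ is non-degenerate of order $\alpha<2$ and strong Markov.
\end{itemize}
Then every local martingale $M$ has the form
\[
M_t=g(X_0)+\int_0^tH_s\cdot dX^c_s+\int_0^t\!\!\int U(s,y)\,(\mu-\nu)(ds,dy)
\]
with $g$ Borel and $H$, $U$ predictable. The law $\bP$ is an extreme point of the set of solutions with its initial distribution, and no other member of that set is locally absolutely continuous with respect to $\bP$.
\end{theorem}

Here is the plan of the paper. Section \ref{s:hitting} contains hitting estimates that depend only on the bounds in Definition \ref{d:nondeg}. They are of the kind introduced by Krylov and Safonov \cite{KS}.

In Section \ref{s:continuity} we use these estimates to study processes that depend only on the current position of $X$. Say that a c\`adl\`ag process $W$ is a \emph{function of $X$ on $[0,T)$} if there is a Borel function $w$ such that, almost surely, $W_t=w(t,X_t)$ for Lebesgue-a.e.\ $t<T$ and, when $\alpha<2$, also at every jump time $t<T$ of $X$.

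Section \ref{s:orthogonal} contains the main argument. We carry out the reasoning of Example \ref{ex:BM} at small random scales, just after a suitably chosen stopping time. This gives the following result, in which the filtration is arbitrary and $X$ need not be Markov.

\begin{theorem}\label{t:ito}
Let $X$ be non-degenerate of order $\alpha\in(0,2]$, and let $M$ be a bounded martingale that is a function of $X$ on $[0,T)$. Then there are a bounded, locally H\"older continuous function $u$ on $[0,T)\times D$ and a predictable process $H$ such that, almost surely, for all $t<T$ we have $M_t=u(t,X_t)$ and
\[
\begin{split}
M_t={}&M_0+\int_0^tH_s\cdot dX_s^c\\
&+\int_0^t\!\!\int\bigl(u(s,X_{s-}+y)-u(s,X_{s-})\bigr)\,(\mu-\nu)(ds,dy).
\end{split}
\]
\end{theorem}

Theorem \ref{t:main} is deduced in Section \ref{s:markov}. In Section \ref{s:examples} we show that it fails if we drop the lower bound on $a$, the upper bound on $a$, or the bound on $b$ from \eqref{e:order2}.

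\section{Hitting estimates for non-degenerate semimartingales}\label{s:hitting}

The methods of this section and the next are known. For diffusions they are due to Krylov and Safonov \cite{KS}. For operators with jumps see, for example, \cite{BL,Sil,Foo,CZ,HH}. We give proofs because we need the estimates for non-Markov processes with general jump kernels.

Write $|\Gamma|$ for the Lebesgue measure of a set $\Gamma$. For $p=(t,x)$ and $r>0$ put
\[
B_r(x):=x+(-r,r)^d,\qquad Q_r(p):=[t,t+r^\alpha)\times B_r(x),\qquad Q_1:=Q_1(0,0).
\]
Let $\cC=\cC(d,\alpha,\Lambda)$ be the class of $\bR^d$-valued semimartingales $Z$ with $Z_0=0$ whose differential characteristics satisfy, at all times,
\begin{equation}\label{e:upper}
r^{\alpha-1}|b^r_t|+r^{\alpha-2}|a_t|+r^\alpha\int(1\wedge|y/r|^2)\,F_t(dy)\le\Lambda,\qquad0<r\le1,
\end{equation}
and
\begin{equation}\label{e:lower}
\begin{cases}
a_t\ge\Lambda^{-1}I,&\text{if }\alpha=2,\\
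F_t(dy)\ge\Lambda^{-1}|y|^{-d-\alpha}\ind\{|y|\le2\sqrt d\}\,dy,&\text{if }\alpha<2.
\end{cases}
\end{equation}
Positive constants $c$ and $C$ may change from line to line. Unless stated otherwise they depend only on $d$, $\alpha$ and $\Lambda$.

\begin{remark}\label{r:scaling}
Let $Z\in\cC$, let $\tau$ be a finite stopping time, and let $\rho\in(0,1]$ be $\cF_\tau$-measurable. The process $(Z_{\tau+\rho^\alpha s}-Z_\tau)/\rho$ has diffusion matrix $\rho^{\alpha-2}a$, jump kernel $\rho^\alpha F(\rho\,\cdot)$ and truncated drifts $\rho^{\alpha-1}b^{\rho r}$. So it satisfies \eqref{e:upper} and \eqref{e:lower}. These conditions are convex in the characteristics. They therefore persist in the filtration generated by $\cF_\tau$ and the rescaled process, and they pass to a regular conditional law of that process given $\cF_\tau$.

Now let $X$ be non-degenerate and fix $K$ and $T$. Note that \eqref{e:order2} implies \eqref{e:upper} with $2\Lambda$ in place of $\Lambda$. Hence there are $\Lambda$ and $r_0\in(0,1]$ with the following property. If $\rho\le r_0$ is $\cF_\tau$-measurable, then, given $\cF_\tau$, the process $(X_{\tau+\rho^\alpha s}-X_\tau)/\rho$ agrees in law with a member of $\cC$ up to and including the time at which $(t,X_t)$ leaves $[0,T)\times K$. To see this, continue the rescaled process after that time with an independent Brownian motion or isotropic stable process. We apply the next two lemmas in this conditional form, with $\cF_\tau$-measurable paths and target sets.
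\end{remark}

\begin{lemma}\label{l:tube}
For each $L<\infty$ there is $\beta<\infty$ such that, for all $Z\in\cC$ and all $L$-Lipschitz paths $\gamma$ with $\gamma(0)=0$,
\[
\bP\{|Z_s-\gamma(s)|<1\text{ for all }s\le t\}\ge e^{-\beta t},\qquad t\ge0.
\]
\end{lemma}

\begin{proof}
Let $g(v):=v_+^3$ and $\psi(x):=g(1-|x|^2)$. Suppose that $|x|<1$, and put $v:=1-|x|^2$ and $v':=1-|x+y|^2$. Then
\[
\psi(x+y)-\psi(x)-y\cdot\nabla\psi(x)=\Phi(x,y)-3v^2|y|^2,
\]
where $\Phi(x,y):=g(v')-g(v)-g'(v)(v'-v)$ is nonnegative by convexity. By It\^o's formula and \eqref{e:upper}, when $Z_s-\gamma(s)=x$ the drift of $\psi(Z-\gamma)$ is at least
\begin{equation}\label{e:barrier}
12v\,x\cdot a_sx+\int_{|y|\le1}\Phi(x,y)\,F_s(dy)-C(1+L)v^2.
\end{equation}
The first two terms are nonnegative. Suppose that $v$ is small. If $\alpha=2$, the first term is at least $cv$. If $\alpha<2$, the second is at least $c$, because $\Phi(x,y)\ge1/4$ when $|y+3x/4|\le1/4$. So \eqref{e:barrier} is nonnegative for small $v$, and it is therefore at least $-\beta v^3$ for all $v\in(0,1]$ and a suitable $\beta$.

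It follows that $e^{\beta s}\psi(Z_s-\gamma(s))$, stopped when $Z-\gamma$ leaves the open unit ball, is a submartingale. It starts at $1$, is at most $e^{\beta s}$, and vanishes at the exit time. The bound follows on taking expectations.
\end{proof}

By scaling, Lemma \ref{l:tube} gives a positive lower bound for tubes of any width. Since $D$ is connected, a non-degenerate process can be led along a polygonal path in $D$. Thus
\begin{equation}\label{e:support}
\begin{gathered}
\text{$(t,X_t)$ enters each nonempty open subset of $(0,\infty)\times D$}\\
\text{with positive probability.}
\end{gathered}
\end{equation}

Let $\Gamma$ be a Borel set in space-time. If $\alpha=2$, say that $Z$ \emph{visits} $\Gamma$ when $(s,Z_s)\in\Gamma$ for a set of times $s$ of positive Lebesgue measure. If $\alpha<2$, say that $Z$ \emph{visits} $\Gamma$ when $(s,Z_s)\in\Gamma$ at some jump time $s$ of $Z$.

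\begin{lemma}\label{l:hit}
For each $\delta>0$ there is $c(\delta)>0$ such that, for all $Z\in\cC$ and all Borel sets $\Gamma\subseteq Q_1$ with $|\Gamma|\ge\delta$,
\[
\bP\{Z\text{ visits $\Gamma$ before $(s,Z_s)$ leaves }Q_1\}\ge c(\delta).
\]
\end{lemma}

\begin{proof}
Let $\sigma\le1$ be the exit time from $Q_1$. Lemma \ref{l:tube} gives $\bP\{\sigma=1\}\ge c_0>0$.

\medskip\noindent\emph{The case $\alpha<2$.}
Choose $\epsilon$ so that a ball of radius $\epsilon$ has volume $\delta/2$. Let $S$ be the first time $s$ at which $|\Delta Z_s|\ge\epsilon$ and $(s,Z_s)\in\Gamma$. Before $\sigma$ such jumps occur at rate at least $c(|\Gamma_s|-\delta/2)_+$, where $\Gamma_s$ is the section of $\Gamma$ at time $s$. Hence
\[
\bP\{S\le\sigma\}\ge c\,\bE\int_0^{S\wedge\sigma}(|\Gamma_s|-\delta/2)_+\,ds\ge\frac{c\delta}2\bigl(c_0-\bP\{S\le\sigma\}\bigr).
\]
Since $S\ne\sigma$, this proves the lemma for $\alpha<2$.

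\medskip\noindent\emph{The case $\alpha=2$: sets of nearly full measure.}
We use Krylov's estimate
\begin{equation}\label{e:krylov}
\bE\int_0^1f(s,Z_s)\,ds\le C\|f\|_{L^{d+1}},\qquad f\ge0\text{ Borel},
\end{equation}
which for processes with jumps goes back to \cite{AP}. We recall its derivation. It suffices to consider $f\in C_c^\infty(\bR^{d+1})$. By \cite[Theorem 2.2.4]{Kr80} (see also the proof of \cite[Lemma 4.1]{Kr20}), there are smooth functions $v^\epsilon$ such that $0\le v^\epsilon\le C\|f\|_{L^{d+1}}$, $|\nabla v^\epsilon|\le v^\epsilon$, $\nabla^2v^\epsilon\le v^\epsilon I$ and
\[
\partial_tv^\epsilon+\tr(A\nabla^2v^\epsilon)-(1+\tr A)v^\epsilon+(\det A)^{1/(d+1)}f^\epsilon\le0
\]
for all symmetric matrices $A\ge0$. Here $f^\epsilon$ is a mollification of $f$. In It\^o's formula for $v^\epsilon(s,Z_s)$, the integrand against $F_s(dy)$ is at most $(1\wedge|y|^2)\sup v^\epsilon$. So the drift of this process is at most $C\|f\|_{L^{d+1}}-cf^\epsilon(s,Z_s)$. Taking expectations and letting $\epsilon\downarrow0$ gives \eqref{e:krylov}.

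By \eqref{e:krylov}, the probability that $\sigma=1$ and $Z$ does not visit $\Gamma$ is at most $C|Q_1\setminus\Gamma|^{1/(d+1)}$. The probability in the lemma is therefore at least $c_0/2$ when $|Q_1\setminus\Gamma|$ is small enough.

Call a box $Q=Q_r(t,x)\subseteq Q_1$ \emph{dense} if $|Q\setminus\Gamma|<\eta|Q|$. For a sufficiently small constant $\eta\in(0,1)$ we obtain the following statement.
\begin{itemize}
\item[$(*)$] Let $Q_r(t,x)$ be dense and let $L<\infty$. Suppose that at a stopping time $\tau$ we have $t-Lr^2\le\tau\le t$, $|Z_\tau-x|_\infty\le Lr$ and $|Z_\tau|_\infty\le1-r/2$. Then, with conditional probability at least $c_L>0$, the process visits $\Gamma$ before it next leaves $Q_1$.
\end{itemize}
Indeed, use Lemma \ref{l:tube} to keep $Z$ within distance $r/2$ of the linear path from $(\tau,Z_\tau)$ to $(t',x)$, where $t':=t+r^2/2$. Then apply the previous paragraph in $Q_{r/2}(t',Z_{t'})\subseteq Q_r(t,x)$.

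\medskip\noindent\emph{The case $\alpha=2$: general sets.}
We use the covering argument of Krylov and Safonov, with stacks as in \cite{IS}. Let $\pi(\delta)$ be the infimum of the probability in the lemma over $Z\in\cC$ and $|\Gamma|\ge\delta$, with $\pi(\delta):=1$ for $\delta>2^d$. It suffices to show that $\pi((1+\eta/2)\delta)>0$ implies $\pi(\delta)>0$.

Fix an integer $n$, and then a number $\rho\in(0,1)$, such that
\[
\frac{n}{(n+1)(1-\eta)}\ge1+\eta,\qquad 2^d(4n\rho^2+d\rho)<\frac{\eta\delta}2.
\]
Subdivide $Q_1$ repeatedly, halving the spatial sides and quartering the time interval. If one of the resulting dyadic boxes is dense and has radius at least $\rho$, then $(*)$ applies with $\tau=0$ and $L=\rho^{-2}$.

Suppose instead that all dense dyadic boxes have radius less than $\rho$. By martingale convergence, the maximal dense dyadic boxes cover $\Gamma$ up to a null set. Their parents are not dense. The union $U$ of these parents is the disjoint union of the maximal ones, so $|\Gamma|\le(1-\eta)|U|$.

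With each parent $Q_R(t,x)$ associate the open stack $(t-nR^2,t)\times B_R(x)$, and let $V$ be the union of the stacks. Consider a line parallel to the time axis and a component $(s_1,s_2)$ of the trace of $V$ on this line. The parents whose stacks make up this component have their traces in $(s_1,s_2+(s_2-s_1)/n)$. Hence
\[
|V|\ge\frac n{n+1}|U|\ge(1+\eta)\delta.
\]
Keep finitely many stacks, and intersect their union with $(0,1)\times B_{1-\rho}(0)$. By the choice of $\rho$, we can do this so that the resulting open set $V'$ has $|V'|\ge(1+\eta/2)\delta$.

The process $(s,Z_s)$ enters $V'$ before leaving $Q_1$ with probability at least $\pi((1+\eta/2)\delta)$. At the entrance time it lies in the closure of a stack. Then $(*)$ applies, with $L=4n+3$, to a dense child of the corresponding parent. We conclude that
\[
\pi(\delta)\ge\min\bigl\{c_{\rho^{-2}},\ c_{4n+3}\,\pi((1+\eta/2)\delta)\bigr\}.\qedhere
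\]
\end{proof}

\section{Continuity of functions of the process}\label{s:continuity}

Let $X$ be non-degenerate of order $\alpha$, and put
\[
m:=3\alpha/4.
\]
Throughout this section $W$ is a bounded adapted c\`adl\`ag process that is a function of $X$ on $[0,T)$, with associated Borel function $w$. We assume that $W_t-\int_0^tg_s\,ds$ is a local martingale, where $g$ is bounded on $\{t<T,\ X_t\in K\}$ for each compact $K\subset D$.

For $p\in[0,T)\times D$ and $r>0$, let $J(p,r)$ be the smallest deterministic closed interval such that, almost surely,
\[
W_s\in J(p,r)\quad\text{for all $s<T$ with }(s,X_s)\in Q_r(p).
\]
By right-continuity it is enough to test this at rational times $s$. The interval is nonempty by \eqref{e:support}. Write $O(p,r)$ for its length.

Fix a compact $K\subset D$, take $\Lambda$ and $r_0$ from Remark \ref{r:scaling}, and let $A$ bound both $|W|$ and the values of $|g|$ on $\{t<T,\ X_t\in K\}$. Because of the jumps, we must keep track of the oscillation at all larger scales, as in \cite{Sil}. Put
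\[
\Theta(p,r):=\max\Bigl\{Ar^m,\ \sup_{R\ge r}(r/R)^mO(p,R)\Bigr\}.
\]

\begin{proposition}\label{p:holder}
There are constants $C_1<\infty$ and $\delta_1>0$, depending only on $d$, $\alpha$ and $\Lambda$, such that
\begin{equation}\label{e:holder}
O(p,\rho)\le C_1(\rho/r)^{\delta_1}\,\Theta(p,r)
\end{equation}
whenever $\rho\le r\le r_0$ and $Q_r(p)\subseteq[0,T)\times K$.

There is a unique continuous function $u$ on $[0,T)\times D$ such that almost surely $W_t=u(t,X_t)$ for all $t<T$. It is bounded and locally H\"older continuous, and $O(p,r)$ is its oscillation on $Q_r(p)\cap([0,T)\times D)$.
\end{proposition}

\begin{proof}
Write $p=(t,x)$, $J(p,r)=[j_0,j_1]$ and $j:=(j_0+j_1)/2$. Let $\epsilon$ be small, and put $r_1:=\epsilon r$ and $r_2:=(4^{-1}\wedge4^{-1/\alpha})r_1$. For every $q\in Q_{r_2}(p)$,
\[
E:=(t+r_1^\alpha/4,\,t+r_1^\alpha)\times B_{r_1/2}(x)\subseteq Q_{r_1}(q)\subseteq Q_{r/2}(p).
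\]
Replacing $W$ by $-W$ if necessary, we may suppose that $\Gamma:=E\cap\{w\ge j\}$ has at least half the measure of $E$.

Fix a time $s$ and work conditionally on $\cF_s$, on the event $\{(s,X_s)\in Q_{r_2}(p)\}$. Let $\sigma$ be the first time from $s$ onwards at which either $W\ge j$ or the space-time process leaves $Q_{r_1}(s,X_s)$. A visit to $\Gamma$ provides a time at which $W\ge j$. So Lemma \ref{l:hit} gives $\bP\{W_\sigma\ge j\mid\cF_s\}\ge c_1$, where $c_1\in(0,1)$ does not depend on $\epsilon$. By optional stopping,
\begin{equation}\label{e:onestep}
W_s\ge j_0+\frac{c_1}2O(p,r)-\bE[(j_0-W_\sigma)_+\mid\cF_s]-Ar_1^\alpha.
\end{equation}

If $X_\sigma\in B_r(x)$, then $W_\sigma\ge j_0$. If $X_\sigma\in B_{2R}(x)$ with $R\ge r$, then $j_0-W_\sigma\le O(p,2R)$. For $r\le R\le1$, the event $\{X_\sigma\notin B_R(x)\}$ requires a jump of size at least $R/2$ during $(s,\sigma]$. By \eqref{e:upper} its conditional probability is at most $C(r_1/R)^\alpha$. Therefore
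\[
\begin{split}
\bE[(j_0-W_\sigma)_+\mid\cF_s]+Ar_1^\alpha
&\le Cr_1^\alpha\Bigl(A+\sum_{k\ge0}(2^kr)^{-\alpha}O(p,2^{k+1}r)\Bigr)\\
&\le C\epsilon^\alpha\,\Theta(p,r),
\end{split}
\]
where the last step uses $m<\alpha$ and $r\le1$. Fix $\epsilon$ so small that $C\epsilon^\alpha\le c_1/4$. Then \eqref{e:onestep}, applied at all rational $s$, gives
\[
O(p,r_2)\le(1-c_1/4)\,\Theta(p,r).
\]

Choose a constant $\theta>0$ with $(\theta r/r_2)^m\le1-c_1/4$. For $R\ge r_2$ we have
\[
(\theta r/R)^mO(p,R)\le(\theta r/r_2)^m\,\Theta(p,r),
\]
and for $R\le r_2$ we have $O(p,R)\le O(p,r_2)$. Hence $\Theta(p,\theta r)\le(1-c_1/4)\Theta(p,r)$. Iterating this inequality gives \eqref{e:holder}.

Since $K$ is arbitrary and $\Theta(p,r)\le2A$ for $r\le1$, the nested intervals $J(p,\rho)$ shrink to a point $u(p)$ as $\rho\downarrow0$, at a locally uniform polynomial rate. If $q\in Q_\rho(p)$, then all small boxes based at $q$ lie in $Q_\rho(p)$, so $u(q)\in J(p,\rho)$. Any two nearby points lie in a small box based at the earlier one, so $u$ is locally H\"older continuous. Applying the definition of $J$ to the countably many boxes with rational data shows that almost surely $W_t=u(t,X_t)$ for all $t<T$. These two facts identify $O(p,r)$ with the oscillation of $u$. Uniqueness follows from \eqref{e:support}.
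\end{proof}

\section{Orthogonal martingales and Doob $h$-transforms}\label{s:orthogonal}

In this section we prove Theorem \ref{t:ito}. We take $M$ to be constant after time $T$, and write $M=M_0+M^c+M^d$ for its decomposition into continuous and purely discontinuous martingales.

Proposition \ref{p:holder} supplies the function $u$. For $t<T$ it gives
\[
\Delta M_t=U(t,\Delta X_t),\qquad\text{where }U(t,y):=u(t,X_{t-}+y)-u(t,X_{t-}).
\]
We have $\bE\int_0^T\!\int U^2\,d\nu=\bE\sum_{t<T}(\Delta M_t)^2<\infty$, and $\nu$ has no atoms in time. So the integral of $U$ against $\mu-\nu$ is a purely discontinuous martingale with the same jumps as $M$ on $[0,T)$. It therefore equals $M^d$ there.

The Kunita--Watanabe decomposition gives
\[
M^c=\int H\cdot dX^c+N,
\]
where $N$ is a continuous square-integrable martingale with $N_0=0$ and $\langle N,X^c\rangle=0$. If $\alpha<2$, then $X^c=0$ and we take $H=0$. If $\alpha=2$, then $\int_0^T|H_s|^2\,ds<\infty$ almost surely, because the path of $X$ on $[0,T]$ lies in a compact subset of $D$.

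It remains to show that $N=0$. We suppose that this is false and derive a contradiction.

\subsection{A time at which $N$ dominates}

Put $\tau_\ell:=\inf\{t:\langle N\rangle_t>\ell\}$. Since $N\ne0$, there are $T'<T$ and a compact $K'\subset D$ such that the event
\[
G_\ell:=\{\tau_\ell<T',\ X_{\tau_\ell}\in K'\}
\]
has positive probability for a set of $\ell$ of positive Lebesgue measure.

Let $K\subset D$ be a compact neighbourhood of $K'$. Take $\chi\in C_c^\infty(\bR^d;\bR^d)$ with $\chi(x)=x$ near $K$. By It\^o's formula,
\[
V:=\chi(X)=V_0+\int\nabla\chi(X)\,dX^c+V^d+\int g_s\,ds,
\]
where $V^d$ is a purely discontinuous local martingale, and $g$ is bounded on $[0,T]$ while $X$ is in any given compact subset of $D$.

Let $Y:=(M^d,V^d)$, stopped at $T'$. Its jumps are bounded and occur only at jump times of $X$. Let $Y^k$ be the compensated sum of the jumps of $Y$ at the times when $|\Delta X|\le1/k$, and put $S^k:=\tr\langle Y^k\rangle$. The measures $dS^k$ decrease to zero almost surely. Each path of $Y-Y^k$ is a Lipschitz function plus finitely many jumps.

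We claim that for almost every $\ell$ the following hold almost surely on $G_\ell$, as $h\downarrow0$:
\begin{gather}
\tau_{\ell+h}-\tau_\ell=(\vartheta+o(1))h\quad\text{with }\vartheta<\infty,\label{e:L1}\\
S^k_{\tau_{\ell+h}}-S^k_{\tau_\ell}=(\epsilon_k+o(1))h\quad\text{with $\epsilon_k\downarrow0$ as }k\to\infty,\label{e:L2}\\
\int_{\tau_\ell}^{\tau_{\ell+h}}|H_s-H_{\tau_\ell}|^2\,ds=o(h).\label{e:L3}
\end{gather}
Here $\vartheta$ and $\epsilon_k$ are random. By Fubini's theorem it suffices to argue path by path. Let $B$ be an increasing function on $[0,T']$. At almost every $\ell$ with $\tau_\ell<T'$, the monotone function $\ell\mapsto B_{\tau_\ell}$ is differentiable. Its derivative is the value at $\tau_\ell$ of the density of the absolutely continuous part of $dB$ with respect to $d\langle N\rangle$.

Taking $B_t=t$ gives \eqref{e:L1}. Taking $B=S^k$ gives \eqref{e:L2}, since $\epsilon_k$ decreases in $k$ and $\int\epsilon_k\,d\ell\le S^k_{T'}\to0$. For $B_t=\int_0^t|H_s-\xi|^2\,ds$ with $\xi\in\mathbb Q^d$, the derivative is $\vartheta|H_{\tau_\ell}-\xi|^2$. Letting $\xi\to H_{\tau_\ell}$ and using the triangle inequality gives \eqref{e:L3}.

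Fix an $\ell$ for which \eqref{e:L1}--\eqref{e:L3} hold and $\bP(G_\ell)>0$. Write
\[
G:=G_\ell,\qquad\bP_G:=\bP(\,\cdot\mid G),\qquad\tau:=\tau_\ell,\qquad p:=(\tau,X_\tau),\qquad\xi:=H_\tau.
\]
All of $G$, $\tau$, $p$ and $\xi$ are $\cF_\tau$-measurable. On $G$ define the random continuous function
\[
w(t,x):=u(t,x)-\xi\cdot\chi(x).
\]
Put $\tilde N_s:=N_s-N_\tau$ for $s\ge\tau$, and define $I$ by
\begin{equation}\label{e:split}
w(s,X_s)-w(p)=\tilde N_s+I_s,\qquad\tau\le s<T.
\end{equation}
The next lemma says that $I$ is negligible compared with $\tilde N$ just after $\tau$.

\begin{lemma}\label{l:small}
Let $R>0$ be a constant, and let $\kappa_n>0$ be $\cF_\tau$-measurable random variables with $\kappa_n\to0$ almost surely on $G$. Put
\[
\zeta_n:=\inf\{s\ge\tau:|\tilde N_s|=R\kappa_n\},\qquad I_n^*:=\sup\{|I_s|:\tau\le s\le\zeta_n,\ s<T\}.
\]
Then $I_n^*/\kappa_n\to0$ in $\bP_G$-probability, and
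\[
\lim_{L\to\infty}\limsup_{n\to\infty}\bP_G\{\zeta_n-\tau>L\kappa_n^2\}=0.
\]
\end{lemma}

\begin{proof}
Fix $L'<\infty$ and consider the stopping times $\sigma_n:=\tau_{\ell+L'\kappa_n^2}$. Since
\[
\bE[\langle N\rangle_{\zeta_n}-\langle N\rangle_\tau\mid\cF_\tau]\le R^2\kappa_n^2,
\]
we have $\bP_G\{\sigma_n<\zeta_n\}\le R^2/L'$. By \eqref{e:L1}, $(\sigma_n-\tau)/\kappa_n^2\to\vartheta L'$. This proves the second assertion. For the first, it now suffices to show that $\kappa_n^{-1}\sup_{[\tau,\sigma_n\wedge T']}|I|\to0$ in probability for each $L'$.

Almost surely on $G$, for all large $n$ we have $\sigma_n<T'$ and $X$ stays in $K$ during $[\tau,\sigma_n]$. On that interval,
\[
I_s=\int_\tau^s(H-\xi)\cdot dX^c+(1,-\xi)\cdot(Y_s-Y_\tau)-\xi\cdot\int_\tau^sg_t\,dt.
\]
Divide each term by $\kappa_n$. The last term then tends to zero uniformly, by \eqref{e:L1}. The bracket of the first tends to zero by \eqref{e:L3}. So the first term tends to zero uniformly in probability, by Lenglart's inequality \cite[I.3.30]{JS}.

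For the middle term, fix $k$. For large $n$ the process $Y-Y^k$ has no jump in $(\tau,\sigma_n]$, so its increments there are of order $\kappa_n^2$. By \eqref{e:L2}, the trace of the predictable bracket of $(Y^k-Y^k_\tau)/\kappa_n$ over $[\tau,\sigma_n]$ tends to $L'\epsilon_k$. Lenglart's inequality gives, for all $\eta,\eta'>0$,
\[
\limsup_{n\to\infty}\bP_G\Bigl\{\sup_{[\tau,\sigma_n]}|Y-Y_\tau|>2\eta\kappa_n\Bigr\}\le\frac{\eta'}{\eta^2}+\bP_G\{L'\epsilon_k\ge\eta'\}.
\]
Let $k\to\infty$ and then $\eta'\downarrow0$. Since $\xi$ is finite, the proof is complete.
\end{proof}

\subsection{Choice of scales}

For each fixed vector $\xi$, the process $M-\xi\cdot V$ satisfies the assumptions of Section \ref{s:continuity}. We may take $A=A_0(1+|\xi|)$ for a deterministic $A_0>0$, and the associated continuous function is $u-\xi\cdot\chi$. Inequality \eqref{e:holder} is a deterministic statement about this function, with constants that do not depend on $\xi$. We may therefore apply it to the random function $w$. From now on $O$ and $\Theta$ refer to $w$.

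We first show that
\begin{equation}\label{e:rough}
\sup_{n\ge0}2^{nm}O(p,2^{-n})=\infty\qquad\text{almost surely on }G.
\end{equation}
Put $r=2^{-n}$ and apply Lemma \ref{l:small} with $R=1$ and $\kappa_n=r^{2\alpha/3}$. With $\bP_G$-probability tending to one, $\zeta_n-\tau\le r^{7\alpha/6}$ and $I^*_n\le\kappa_n/2$. By Lemma \ref{l:tube}, for large $n$ the process $X$ stays in $B_r(X_\tau)$ during $[\tau,\tau+r^{7\alpha/6}]$ with $\bP_G$-probability at least $\exp(-\beta r^{\alpha/6})$. When all of this happens, \eqref{e:split} at time $\zeta_n$ gives $O(p,r)\ge r^{2\alpha/3}/2$. Since $2\alpha/3<m$, we obtain \eqref{e:rough}.

Call the numbers $2^j$, $j\in\mathbb Z$, dyadic. By \eqref{e:rough} and the boundedness of $w$, there is a largest dyadic $r_n\le2^{-n}$ such that
\[
r_n^{-m}O(p,r_n)\ge A\quad\text{and}\quad r_n^{-m}O(p,r_n)\ge\rho^{-m}O(p,\rho)\ \text{ for all dyadic }\rho\ge r_n.
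\]
Then $\Theta(p,r_n)\le2^mO(p,r_n)$. For the rest of the section put
\[
\kappa_n:=O(p,r_n)/10.
\]
The variables $r_n$ and $\kappa_n$ are positive and $\cF_\tau$-measurable, and $\kappa_n\to0$ because $w$ is continuous.

Put $\lambda:=2\vee2^{1/\alpha}$ and $R_0:=10(2\lambda)^m$, and consider the box
\[
Q^n:=Q_{\lambda r_n}(p).
\]
For all $n$ beyond a deterministic index, $\lambda r_n\le r_0$ and $Q^n\subseteq[0,T)\times K$. We consider only such $n$. Since $O(p,\lambda r_n)\le\lambda^m\Theta(p,r_n)$,
\begin{equation}\label{e:big}
|w-w(p)|\le R_0\kappa_n\quad\text{on }Q^n.
\end{equation}

By the definition of $\kappa_n$, there are a point $q_n\in Q_{r_n}(p)$ and a sign $e_n\in\{-1,1\}$ with
\[
e_n(w(q_n)-w(p))<-4\kappa_n.
\]
We choose them to be $\cF_\tau$-measurable by taking $q_n$ from a fixed countable dense set. For $\rho\ge r_n$ we have $Q_\rho(q_n)\subseteq Q_{\lambda\rho}(p)$, and so
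\[
\Theta(q_n,r_n)\le\lambda^m\Theta(p,r_n)\le R_0\kappa_n.
\]
Fix a constant $\theta\in(0,1)$ with $C_1\theta^{\delta_1}R_0\le1$. By \eqref{e:holder}, the oscillation of $w$ on
\[
\Gamma^n:=Q_{\theta r_n}(q_n)\subseteq Q^n
\]
is at most $\kappa_n$. Hence
\begin{equation}\label{e:target}
e_n(w-w(p))<-3\kappa_n\quad\text{on }\Gamma^n.
\end{equation}
The ratio $|\Gamma^n|/|Q^n|=(\theta/\lambda)^{d+\alpha}$ is deterministic and does not depend on $n$.

\subsection{The change of measure}

We now condition $e_n\tilde N$ not to fall to $-\kappa_n$, as in \eqref{e:tilt}.

\bigskip\noindent{\bf Proof of Theorem \ref{t:ito}.}
Put $R:=R_0+2$ and
\[
\varrho_n:=\inf\bigl\{s\ge\tau:e_n\tilde N_s\in\{-\kappa_n,R\kappa_n\}\bigr\}.
\]
Define
\[
Z^n_s:=1+\frac{e_n\tilde N_{s\wedge\varrho_n}}{\kappa_n}\quad\text{on }G\cap\{s\ge\tau\},\qquad Z^n_s:=1\quad\text{otherwise}.
\]
This is a continuous martingale with values in $[0,R+1]$, and $\langle Z^n,X^c\rangle=0$. Let $d\bP^n:=Z^n_\infty\,d\bP$. Then $\bP^n=\bP$ on $\cF_\tau$.

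By Girsanov's theorem \cite[III.3.24]{JS}, $X$ has the same characteristics under $\bP^n$ as under $\bP$. In particular it is non-degenerate under $\bP^n$, with the same constants. Let $E_n$ be the event that $G$ occurs and that, after $\tau$, the process $(s,X_s)$ enters $\Gamma^n$ before it leaves $Q^n$. Lemma \ref{l:hit}, applied under $\bP^n$, gives $\bP^n(E_n)\ge c\,\bP(G)$ with $c>0$ independent of $n$. Therefore
\begin{equation}\label{e:positive}
\bP_G\bigl(E_n\cap\{Z^n_\infty>0\}\bigr)\ge\frac c{R+1}.
\end{equation}

Suppose that $E_n$ occurs and $Z^n_\infty>0$. Let $s\ge\tau$ be a time, before the exit from $Q^n$, at which $(s,X_s)\in\Gamma^n$. There are two cases.
\begin{itemize}
\item If $s\le\varrho_n$, then $e_n\tilde N_s\ge-\kappa_n$. By \eqref{e:split} and \eqref{e:target}, $|I_s|\ge2\kappa_n$.
\item If $s>\varrho_n$, then $(\varrho_n,X_{\varrho_n})\in Q^n$. Moreover $e_n\tilde N_{\varrho_n}=R\kappa_n$, because $Z^n_\infty>0$. By \eqref{e:split} and \eqref{e:big}, $|I_{\varrho_n}|\ge2\kappa_n$.
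\end{itemize}
In the notation of Lemma \ref{l:small} we have $\varrho_n\le\zeta_n$, so $I_n^*\ge2\kappa_n$ in both cases. Thus \eqref{e:positive} contradicts Lemma \ref{l:small}. We conclude that $N=0$. \qed

\section{Markov processes and extremal solutions}\label{s:markov}

We use the theorem of Jacod and Yor in the following form \cite[III.4.27 and III.4.29]{JS}. For a solution $\bP$ of the martingale problem, these statements are equivalent.
\begin{itemize}
\item Every bounded martingale has the representation in Theorem \ref{t:main}.
\item Every local martingale has that representation.
\item $\bP$ is extremal among the solutions with its initial law.
\item $\bP$ is the only such solution that is locally absolutely continuous with respect to $\bP$.
\end{itemize}

\bigskip\noindent{\bf Proof of Theorem \ref{t:main}.}
Fix $T>0$ and a bounded Borel function $f$. Let $M$ be the c\`adl\`ag version of $\bE[f(X_T)\mid\cF_t]$. We check that $M$ is a function of $X$ on $[0,T)$.

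If $X$ is strong Markov, the optional section theorem gives $M_t=v(t,X_t)$ for all $t<T$, almost surely.

Suppose instead that $\alpha=2$ and that $X$ is only Markov. Let $\cF^0_t:=\sigma(X_s:s\le t)$. The increasing function $t\mapsto\bE\bigl[\bE[f(X_T)\mid\cF^0_t]^2\bigr]$ has at most countably many discontinuities. At every other $t<T$,
\[
M_t=\bE[f(X_T)\mid\cF_t^0]=\bE[f(X_T)\mid X_t]\quad\text{a.s.}
\]
Let $w(t,X_t)$ be the conditional expectation of $M$ given $(t,X_t)$ under the measure $dt\otimes\bP$ on $[0,T)\times\Omega$. For almost every $t$ we then have $w(t,X_t)=\bE[M_t\mid X_t]=M_t$ almost surely, as required.

Theorem \ref{t:ito} therefore applies to $M$. Since $X_T=X_{T-}$ almost surely, $M_{T-}=f(X_T)$. So for every $s<T$,
\begin{equation}\label{e:onetime}
f(X_T)=u(s,X_s)+\int_s^TH_t\cdot dX^c_t+\int_s^T\!\!\int U(t,y)\,(\mu-\nu)(dt,dy),
\end{equation}
where $u(s,\cdot)$ is bounded and continuous.

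Let $\mathcal H$ be the space of terminal values of the $L^2$-bounded martingales that have the form stated in the theorem. It is closed in $L^2(\bP)$ by the It\^o isometry. We claim that it contains every product $\prod_{i=0}^nf_i(X_{t_i})$, where $0=t_0<\dots<t_n$ and the $f_i$ are bounded and Borel. This is clear for $n=0$. For $n\ge1$, apply \eqref{e:onetime} with $f=f_n$, $T=t_n$ and $s=t_{n-1}$, and multiply by $\prod_{i<n}f_i(X_{t_i})$. This factor is bounded and $\cF_s$-measurable, so it can be taken inside the integrals. What remains is a product over $t_0,\dots,t_{n-1}$, and the claim follows by induction.

Such products span a dense subspace, so $\mathcal H=L^2(\bP)$. Every bounded martingale therefore has the required representation, and the other assertions follow from the equivalences above. \qed

\begin{corollary}
Suppose that the coefficients of $L$ satisfy the bounds \eqref{e:order2} on each compact subset of $[0,\infty)\times\bR^d$. Then:
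\begin{itemize}
\item every Markov solution is strong Markov;
\item a proper convex combination of two distinct solutions with the same initial law is never Markov;
\item if all solutions with a given initial law are Markov, there is at most one.
\end{itemize}
\end{corollary}

\begin{proof}
For a Markov solution we have just seen that $\bE[f(X_T)\mid\cF_t]=u(t,X_t)$ for all $t<T$ simultaneously. Optional stopping gives the first assertion. A proper convex combination of distinct solutions is a solution that is not extremal, which gives the other two.
\end{proof}

\section{Degenerate coefficients}\label{s:examples}

A Brownian motion can be hidden on a Cantor set of positive measure by a change of scale whose derivative vanishes on that set. This is the one-dimensional obstruction identified in \cite{CU}. We adapt it to show that the local bounds on $a$ and $b$ in \eqref{e:order2} are all needed, even for continuous, time-homogeneous strong Markov processes.

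Let $E\subset\bR$ be compact, nowhere dense and of positive measure. Let $\varphi\ge0$ be a smooth function that vanishes exactly on $E$ and equals $1$ outside a bounded set. Then $\varphi'=0$ on $E$, and $q(z):=\int_0^z\varphi$ is a homeomorphism of $\bR$.

Let $B$, $W^1$ and $W^2$ be independent Brownian motions. For $k=\ind_{E^c}$ or $k=\varphi^2$, the additive functional $\int_0^tk(B_s)\,ds$ is continuous and increases strictly to infinity. Let $\gamma$ be its inverse, and put $\bar B_t:=B_{\gamma_t}$. The process $\bar B$ spends zero Lebesgue time in $E$. Nevertheless,
\[
N_t:=\int_0^t\ind_E(\bar B_s)\,d\bar B_s=\int_0^{\gamma_t}\ind_E(B_s)\,dB_s
\]
is a non-constant continuous local martingale.

\begin{example}
Take $k=\varphi^2$ and $X:=q(\bar B)$. This process is strong Markov. By It\^o's formula it solves the martingale problem with $a=1$ and
\[
b=\frac{\varphi'}{2\varphi^2}\circ q^{-1}\quad\text{off }q(E),\qquad b=0\quad\text{on }q(E).
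\]
The continuous local martingale $N$ is adapted to the filtration of $X$, and $\langle N,X^c\rangle=0$ because $\varphi\ind_E=0$. So martingale representation fails and the solution is not extremal. The only condition in \eqref{e:order2} that is violated is the bound on $b$.
\end{example}

\begin{example}
In three dimensions the drift can be removed. Put
\[
\sigma_1^2:=\varphi^2+\tfrac12(\varphi')_-,\qquad\sigma_2^2:=\varphi^2+\tfrac12(\varphi')_+,
\]
and define
\[
Y^i:=\int\sigma_i(B)\,dW^i\quad(i=1,2),\qquad Y^3:=q(B)+(Y^1)^2-(Y^2)^2.
\]
Since $\frac12\varphi'+\sigma_1^2-\sigma_2^2=0$, the process $Y$ is a continuous local martingale. It is strong Markov, being a homeomorphic image of $(Y^1,Y^2,B)$. We have $B=\pi(Y)$, where $\pi(x):=q^{-1}(x_3-x_1^2+x_2^2)$.

The time-changed process $X_t:=Y_{\gamma_t}$ is again a continuous strong Markov local martingale. Since $\sigma_1$, $\sigma_2$ and $\varphi$ vanish on $E$, it solves the martingale problem with $b=0$, $F=0$ and
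\[
a(x)=S(x)\,\frac{\operatorname{diag}(\sigma_1^2,\sigma_2^2,\varphi^2)}{k}(\pi(x))\,S(x)^{\top},\qquad
S(x):=\begin{pmatrix}1&0&0\\0&1&0\\2x_1&-2x_2&1\end{pmatrix},
\]
for $\pi(x)\notin E$. On $\pi^{-1}(E)$, where $X$ spends no time, we put $a(x):=I$. The matrix $a(x)$ is then positive definite at every point of $\bR^3$. If $k=\ind_{E^c}$, then $a$ is locally bounded. If $k=\varphi^2$, then $a^{-1}$ is locally bounded.

In both cases $\bar B=\pi(X)$, so $N$ is a local martingale in the filtration of $X$, and $\langle N,X\rangle=0$. Thus neither solution is extremal.
\end{example}

\end{document}
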